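\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath}
\title{Quantization for elliptic equations of arbitrary order with exponential non-linearity in supercritical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{trm}{Theorem}
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lemma}[trm]{Lemma}
\newtheorem{cor}[trm]{Corollary}
\newenvironment{proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\de}{\partial}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
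\DeclareMathOperator{\dv}{div}

\begin{document}
\maketitle

\begin{abstract}
In an open set $\Omega\subset\R^n$ we study positive solutions with bounded energy of
$(-\Delta)^{\sigma/2}u_k=\lambda_ku_ke^{u_k^2}$, where $0<\lambda_k\to0$ and the order $\sigma$ is any real number in $]0,n[$. If $\sigma$ is not an integer, we prove that no energy is lost in the interior as $k\to\infty$. If $\sigma$ is an integer, we prove that the lost energy is $(4\pi)^{\sigma/2}\Gamma(1+\sigma/2)$ times the weight of a stationary integral varifold of codimension $\sigma$. This covers the polyharmonic operator $(-\Delta)^m$ in every dimension $n>2m$.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be open and let $0<\sigma<n$. We consider a bounded sequence $(u_k)$ in $H^{\sigma/2}(\R^n)$ of functions which are positive and of class $C^1$ in $\Omega$ and satisfy, in the sense of distributions,
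\begin{equation}\label{eq}
(-\Delta)^{\sigma/2}u_k=\lambda_ku_ke^{u_k^2}\ \text{ in }\Omega,\qquad 0<\lambda_k\to0 .
\end{equation}
No further condition is imposed outside $\Omega$. Testing \eqref{eq} with cut-offs of $u_k$ shows that, for a subsequence,
\begin{equation}\label{nu}
u_k\rightharpoonup u_\infty\ \text{ in }H^{\sigma/2}(\R^n),\qquad
\lambda_ku_k^2e^{u_k^2}dx\rightharpoonup\nu\ \text{ as Radon measures in }\Omega .
\end{equation}
The measure $\nu$ records the energy lost in the limit. Indeed, as we check in Section \ref{sec4},
\begin{equation}\label{defect}
\lim_{k\to\infty}\big\|(-\Delta)^{\sigma/4}\big(\zeta(u_k-u_\infty)\big)\big\|_{L^2}^2=\int\zeta^2d\nu
\quad\text{for }\zeta\in C_c^\infty(\Omega).
\end{equation}
Set
$$\Lambda_\sigma:=(4\pi)^{\sigma/2}\,\Gamma(1+\sigma/2).$$
For $\sigma=2m$ this is the sharp constant in Adams' inequality \cite{Ad} for $H_0^m$ in dimension $2m$. In that critical dimension the following is known.

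\begin{trm}[Druet \cite{Dr}; Martinazzi and Struwe \cite{MS}]\label{trm1}
Let $\Omega\subset\R^{2m}$ be bounded and smooth, and let $(u_k)$ be a bounded sequence in $H_0^m(\Omega)$ of smooth positive solutions of \eqref{eq} with $\sigma=2m$. Then every limit point of $\int_\Omega|\nabla^mu_k|^2dx$ is an integer multiple of $\Lambda_{2m}$.
\end{trm}

The case $m=1$ is due to Druet, after work of Adimurthi and Struwe \cite{AS}; see also \cite{DT}. Struwe \cite{St} treated $m=2$ with Navier conditions. The general case is proved in \cite{MS}, where the exponent is normalized as $mu^2$. For odd $\sigma=n$ the first bubble was analysed in \cite{MMS}.

Here we settle the corresponding problem when the dimension exceeds the order.

\begin{trm}\label{trm2}
Let $0<\sigma<n$ and assume \eqref{eq}, \eqref{nu}.
\begin{itemize}
\item[(i)] If $\sigma\notin\N$, then $\nu=0$. Hence $u_k\to u_\infty$ strongly in $H^{\sigma/2}_{\loc}(\Omega)$.
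\item[(ii)] If $\sigma\in\N$, then $\nu=\Lambda_\sigma\,\vartheta\,\cH^{n-\sigma}|_\Sigma$, where $\Sigma\subset\Omega$ is countably $(n-\sigma)$-rectifiable, $\vartheta$ takes positive integer values, and the varifold $(\Sigma,\vartheta)$ is stationary in $\Omega$.
\end{itemize}
\end{trm}

\begin{cor}\label{cor}
Let $n>2m$, and let $(u_k)$ be smooth positive solutions of $(-\Delta)^mu_k=\lambda_ku_ke^{u_k^2}$ in $\Omega\subset\R^n$, with $0<\lambda_k\to0$ and $u_k\rightharpoonup u_\infty$ in $H^m_{\loc}(\Omega)$. Then for a subsequence
$$|\nabla^mu_k|^2dx\rightharpoonup|\nabla^mu_\infty|^2dx+(4\pi)^mm!\,\|V\|,$$
where $V$ is a stationary integral $(n-2m)$-varifold in $\Omega$.
\end{cor}

Thus the half-Laplacian concentrates on generalized minimal hypersurfaces with density in $\pi\N$, and the bi-Laplacian concentrates in codimension four with density in $32\pi^2\N$. Adding dummy variables to a sequence that concentrates inside a domain of $\R^{2m}$ gives examples with $V\ne0$. The same device recovers from Corollary \ref{cor} the quantization at interior points in dimension $2m$. We do not treat concentration at $\de\Omega$, and the positivity of $u_k$ is essential to our proof.

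We know of no published result on the structure of $\nu$ for $n>\sigma$. The analogous question for harmonic maps is the energy identity of Lin and Rivi\`ere \cite{LR} and of Naber and Valtorta \cite{NV}. Integrality of the limit varifold holds for the Allen--Cahn equation \cite{HT} and for the abelian Higgs model \cite{PS1}, but it fails for the Ginzburg--Landau equation \cite{PS2}. For $-\Delta u=e^u$ in dimension $n\ge3$, small-energy regularity and blow-up are studied in \cite{DH} and \cite{FWWW}.

The proofs of Theorem \ref{trm1} classify the bubbles and then control the necks by ordinary differential inequalities for spherical averages. For $n>\sigma$ neither step is at our disposal. Moreover, for general $\sigma$ we have no exact monotonicity formula, and the potential term has the unfavourable sign. Our proof uses neither a classification of bubbles nor small-energy regularity. As in \cite{MS}, we follow the averages of $u_k$ through the logarithmic scales and compare the energy between scales with a term of Pohozaev type. The new point is a sharp one-sided inequality, valid at most points and most scales, whose two sides have the same total integral. It must therefore be an equality, and this determines the profile of $u_k$.

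Several tools are borrowed. The stress of a pair interaction goes back to Irving and Kirkwood \cite{IK}. Limit stresses are treated as varifolds following Ambrosio and Soner \cite{AmS}. Marstrand's theorem is used as in \cite{MSW}, and the final slicing relies on Allard's constancy lemma \cite{Al2}.

\medskip

Section \ref{sec2} decomposes the energy into scales and gives the basic estimates. Section \ref{sec3} proves the quantization when $\nu$ is a multiple of a plane, and Section \ref{sec4} reduces the general case to this one. Three auxiliary lemmas are in the Appendix.

Constants $C$ never depend on $k$. We put $d:=n-\sigma$, identify a linear subspace $P$ with the orthogonal projection onto it, and write $A:A'=\sum A_{ij}A'_{ij}$. The integral of a function or matrix field $A$ against a measure $\beta$ is $\pair A\beta$, and $\|\beta\|$ is the total variation of $\beta$.

\section{Decomposition into scales}\label{sec2}

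\subsection{The local problem}

Let $G$ be the Riesz kernel with symbol $|\xi|^{-\sigma}$. In this section and the next we consider positive functions $u=u_k\in C^1(\overline{B_2})$ and numbers $0<\lambda=\lambda_k\to0$, and we usually omit the index $k$. Define the measures
$$F:=\lambda e^{u^2}dx|_{B_2},\qquad\mu:=uF,\qquad e:=u\mu .$$
We only assume the following.
\begin{itemize}
\item[$(H_1)$] $e\rightharpoonup\nu$ on $\R^n$, where $0<\|\nu\|<\infty$ and $\nu(\de B_2)=0$.
\item[$(H_2)$] The functions $u-G*\mu$ are uniformly bounded from below on $B_2$ and are bounded in $C^1_{\loc}(B_2)$.
\end{itemize}
Since $\lambda\to0$, we have $e(\{u\le L\})\to0$ for each $L$, and $\|F\|+\|\mu\|\to0$.

We always write $r=e^{-t}$ and $r_s=e^{-s}$, and we refer to $t$ and $s$ as times. The heat kernel representation of $G$ reads
$$G=\int_\R g_t\,dt,\qquad g_t(w):=c_0r^{-d}e^{-|w|^2/2r^2},\qquad c_0=\frac{2^{1-\sigma/2}}{(2\pi)^{n/2}\Gamma(\sigma/2)} .$$
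For $a,j\ge0$ we have
\begin{equation}\label{g}
g_t\le e^{da}g_{t-a},\qquad(1+|w|/r)^jg_t\le C_jg_{t-1},\qquad\de_tg_t=(d-|w|^2/r^2)g_t .
\end{equation}
Put
$$\Theta_t:=g_t*\mu,\qquad U_t:=\int_0^t\Theta_s\,ds,\qquad V_t:=\int_t^\infty\Theta_s\,ds,\qquad h:=u-V_0 .$$
Then $u=U_t+V_t+h$, and $h$ satisfies the bounds in $(H_2)$.

We spread the energy over the times $t>0$ in two ways. With $\tau(x):=u(x)^2/\sigma$, let
$$S_t:=\Theta_t\,\mu,\qquad F_t:=\sigma1_{\{t<\tau\}}F,\qquad\cS:=S_t\,dt,\qquad\cF:=F_t\,dt .$$
Thus $\cS$ and $\cF$ are measures on $B_2\times]0,\infty[$. The space marginal of $\cF$ is $e$. That of $\cS$ is $V_0\mu\le e+C\mu$, and $\|V_0\mu-e\|\to0$ by $(H_1)$ and $(H_2)$.

\subsection{The stress}

Write $g_t=\phi_t*\phi_t$, where $\phi_t(w)=c_1r^{-(n+d)/2}e^{-|w|^2/r^2}$. Then
\begin{equation}\label{gauss}
\phi_t(p-y)\phi_t(p-y')=g_t(y-y')\,\gamma_t\Big(p-\frac{y+y'}2\Big),
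\end{equation}
where $\gamma_t$ is the centred Gaussian density with covariance $r^2I/4$. Let $v_t:=\phi_t*\mu$. We define two positive semidefinite matrix-valued measures by
$$N_t:=r^2\,\nabla v_t\otimes\nabla v_t\,dx,$$
$$\pair A{T_t}:=\iint g_t(w)\int_0^1A(y'+aw):\frac{w\otimes w}{r^2}\,da\,d\mu(y)d\mu(y'),\qquad w=y-y'.$$
Bold letters denote integrals over later times:
$$\bS_t:=\int_t^\infty S_s\,ds=V_t\mu,\qquad\bT_t:=\int_t^\infty T_s\,ds,\qquad\bN_t:=\int_t^\infty N_s\,ds .$$
By \eqref{gauss} and \eqref{g},
\begin{equation}\label{kernels}
r^2\!\int\nabla\phi_t(p-y)\otimes\nabla\phi_t(p-y')\,dp=g_t(w)\Big(I-\frac{w\otimes w}{r^2}\Big),\qquad
\int_t^\infty\!g_s\frac{|w|^2}{r_s^2}\,ds=g_t+d\int_t^\infty\!g_s\,ds .
\end{equation}
Hence $\bT_t(\R^n)+\bN_t(\R^n)=\|\bS_t\|I$ and $\tr\bT_t(\R^n)=d\,\|\bS_t\|+\|S_t\|$. If $d$ is an integer, it follows that for every $d$-plane $P$
\begin{equation}\label{PD}
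\bT_t(\R^n):P^\perp=\|S_t\|+\bN_t(\R^n):P .
\end{equation}
These identities do not use the equation, so they also hold for every restriction of $\mu$.

To localize them, let $\omega_{x,t}(y):=(1+|y-x|/r)^{-n-1}$ and, for $t\ge0$,
$$\cR_t:=\int_{-2}^\infty e^{-|t-s|}S_s\,ds+1_{\{t<2\tau\}}F+r\mu,\qquad
\cE(x,t):=r^{-d}\pair{\omega_{x,t}}{\cR_t}+\lambda r^{\sigma/2}.$$
Since $\|S_s\|\le Cr_s^{-d}\|\mu\|^2$ and $\|\cS\|\le C$, we have
\begin{equation}\label{R}
\int_0^\infty\|\cR_t\|\,dt\le C,\qquad\|\cR_t\|\to0\ \text{ for each fixed }t .
\end{equation}
Also $S_t+S_{t-1}\le C\cR_t$ by \eqref{g}. The inequality $|x-y|^2+|x-y'|^2\ge\frac12|x-y|^2+\frac14|y-y'|^2$ gives
\begin{equation}\label{Theta2}
\Theta_t(x)^2\le Cr^{-d}\pair{\omega_{x,t}}{S_{t-1}}\le C\cE(x,t).
\end{equation}

\begin{lemma}\label{local}
Let $t\ge0$ and $B=B_{Rr}(x)\subset B_\rho$, where $\rho<2$. Let the matrix field $A$, the function $\zeta$ and the $C^1$ vector field $X$ vanish outside $B$, with $|A|+r|\nabla A|\le1$ and $|\zeta|+r|\nabla\zeta|\le1$. Then, with $C$ depending on $R$ and $\rho$,
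\begin{gather}
|\pair A{\bT_t+\bN_t-\bS_tI}|+|\pair\zeta{\tr\bT_t-d\,\bS_t}|+F(B)\le Cr^d\cE(x,t),\label{loc1}\\
|\pair{\nabla X}{\bT_t}-\pair{\dv X}F|\le Cr^{d-1}\cE(x,t)\|X\|_\infty .\label{loc2}
\end{gather}
\end{lemma}

\begin{proof}
Both $\pair A{T_s}$ and $\pair A{N_s}$ are integrals over a pair $(y,y')$ and a point $p$. This point lies on the segment $[y,y']$ in the first case and is distributed as in \eqref{gauss} in the second. We have
$$|A(p)-A(y)|\le C\frac{|p-y|}r\Big(1+\frac{|p-y|}r\Big)^{n+1}\omega_{x,t}(y).$$
So for $s\ge t$, replacing $A(p)$ by $A(y)$ costs at most $Ce^{t-s}\pair{\omega_{x,t}}{S_{s-1}}$, by \eqref{g}. The integral of this error over $s\ge t$ is at most $Cr^d\cE$. After the replacement, \eqref{kernels} shows that the first term in \eqref{loc1} vanishes and that the second equals $|\pair\zeta{S_t}|$. On $\{t\ge2\tau\}$ the density of $F$ is at most $\lambda r^{-\sigma/2}$. This proves \eqref{loc1}.

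Symmetrizing in $y$ and $y'$ we find
\begin{equation}\label{TX}
\pair{\nabla X}{T_s}=-2\pair{X\cdot\nabla\Theta_s}\mu .
\end{equation}
For fixed $k$ the density of $\mu$ is $C^1$ in $B_2$, so $\nabla\Theta_s=O(r_s^\sigma)$ on $B$, and we may integrate over $s\ge t$. Since $\nabla F=2\mu\nabla u$ in $B_2$, we obtain
$$\pair{\nabla X}{\bT_t}=\pair{\dv X}F+2\pair{X\cdot\nabla(U_t+h)}\mu .$$
Finally,
\begin{equation}\label{gradU}
r|\nabla U_t|\le C\int_0^te^{s-t}\Theta_{s-1}\,ds ,
\end{equation}
so $r|\nabla(U_t+h)|\mu\le C\cR_t$ on $B$. This gives \eqref{loc2}.
\end{proof}

Taking $t=0$ and using \eqref{R}, we see that every weak limit of $\bT_0$ in $B_2$ has the form $A\nu$ with
\begin{equation}\label{limit}
0\le A\le I,\qquad\tr A=d,\qquad\dv(A\nu)=0 .
\end{equation}

Next let $\chi(a):=(1-a/4)_+^3$ and define
$$D(x,t):=r^{-d}\int\chi\Big(\frac{|y-x|^2}{r^2}\Big)d\bS_t(y),\qquad
W(x,t):=r^{-d-2}\int_{B_r(x)}(y-x)\otimes(y-x):d\bN_t(y).$$

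\begin{lemma}\label{mono}
If $t\ge0$ and $B_{2r}(x)\subset B_\rho$ with $\rho<2$, then $\de_tD+C^{-1}W\le C\cE$ at $(x,t)$.
\end{lemma}

\begin{proof}
Let $X(y)=\chi\,(y-x)$, where $\chi$ and $\chi'$ are evaluated at $|y-x|^2/r^2$. By Lemma \ref{local}, up to errors bounded by $Cr^d\cE$,
$$0=\pair{\nabla X}{\bT_t}=\Big\langle d\,\chi+2\chi'\frac{|y-x|^2}{r^2},\bS_t\Big\rangle-2\Big\langle\chi'\frac{(y-x)\otimes(y-x)}{r^2},\bN_t\Big\rangle .$$
The first term on the right equals $r^d\de_tD+\pair\chi{S_t}$. The second, including its sign, is at least $C^{-1}r^dW$.
\end{proof}

\subsection{Typical points and scales}

We say that an asymptotic statement about sequences $(x,t)=(x_k,t_k)$ holds \emph{typically} if the following is true. For each $\eta>0$ there are sets $Z=Z_k\subset B_2\times]0,\infty[$, with $\cS(Z^c)\le\eta$ for large $k$, such that the statement holds along every sequence $(x_k,t_k)\in Z_k$.

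Bounds and limits are then uniform on $Z$, and the constants in $O(\cdot)$ and $\asymp$ may depend on $\eta$. In particular, typical convergence is the same as convergence in $\cS$-measure. Countably many typical statements can be imposed at once, and $Z$ may be taken compact. We write $Z_t$ for its section at time $t$. By $(H_1)$, $x$ typically stays in a compact subset of $B_2$. Since $\|S_t\|\le Cr^{-d}\|\mu\|^2$, typically $t\to\infty$.

\begin{lemma}\label{comp}
\begin{itemize}
\item[(a)] Let $\beta_t$ be positive measures with $\int_0^\infty\|\beta_t\|dt=O(1)$. Then typically $\pair{\omega_{x,t}}{\beta_t}=O(S_t(B_r(x)))$. The same holds with $o$ in place of $O$.
\item[(b)] If $\cS(Z^c)\le\eta^2$, then $S_t(B_r(x)\setminus Z_t)\le\eta S_t(B_r(x))$ outside a set of $\cS$-measure $C\eta$.
\item[(c)] For fixed $a\ge0$, a statement that holds typically at $(x,t)$ holds typically at $(x,t-a)$.
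\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from Lemma \ref{cover} in the Appendix and Chebyshev's inequality. Part (c) follows from $S_t\le e^{da}S_{t-a}$.
\end{proof}

\begin{prop}\label{size}
Typically, for every fixed $R\ge1$ and with $B=B_{Rr}(x)$,
\begin{gather}
t<\tau(x),\qquad u(x)\asymp U_t(x)\asymp V_t(x)\asymp\sqrt t,\qquad\Theta_t(x)\asymp1/\sqrt t,\label{s1}\\
\cE(x,t)+W(x,t)=O(1/t),\qquad S_t(B)\asymp r^d/t,\qquad\bS_t(B)\asymp r^d,\label{s2}\\
\sup_B|U_t-U_t(x)|=O(1),\qquad(\sigma F-F_t)(B)=o(r^d/t).\label{s3}
\end{gather}
If $\beta$ is a positive measure with $\|\beta\|\to0$, then typically
\begin{equation}\label{max}
\beta(B)=o(r^d).
\end{equation}
Moreover, $\liminf_{\rho\to0}\rho^{-d}\nu(B_\rho(x))>0$ for $\nu$-almost every $x$.
\end{prop}

\begin{proof}
\emph{Step 1.} Fix $\eta\in]0,1[$. We may restrict $x$ to a compact subset of $B_2$ and choose $t_*$ so that Lemma \ref{mono} applies for $t\ge t_*$. Define $t^*(x)$ by $V_{t^*}(x)=\eta V_0(x)$. Then $\cS(\{t>t^*\})=\eta\|\cS\|$. Put
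$$a(x,t):=\pair{\omega_{x,t}}{\cR_t}/\bS_t(B_r(x)).$$
On $\{x:t\le t^*(x)\}$ we have $\bS_0\le\eta^{-1}\bS_t$. Hence Lemma \ref{cover} and \eqref{R} give
$$\int\int_0^{t^*(x)}a(x,t)\,dt\,d\bS_0(x)\le C/\eta .$$
After discarding a set of points $x$ of $\bS_0$-measure at most $\eta$, we have $\int_0^{t^*}a\,dt\le C\eta^{-2}$. Now $\cE\le CaD+\lambda r^{\sigma/2}$ and $D(x,t_*)\le C$. Lemma \ref{mono}, Gronwall's inequality and \eqref{Theta2} then yield, with $C$ depending on $\eta$,
\begin{gather}
D(x,t)\le C(D(x,s)+\lambda)\le C\qquad\text{for }t_*\le s\le t\le t^*(x),\label{G1}\\
\int_{t_*}^{t^*(x)}\big(\cE+W+\Theta_t(x)^2\big)\,dt\le C .\label{G2}
\end{gather}

\emph{Step 2.} Typically $u(x)\to\infty$ and $V_0(x)=u(x)+O(1)$. The set $\{U_t<\eta V_0\}$ has $\cS$-measure $\eta\|\cS\|$, so typically $U_t\asymp V_t\asymp u$. By \eqref{G2}, $U_t=O(\sqrt t)$.

Let $Y:=\{u^2\le\sigma t-\sqrt t\}$. On $Y$ the density of $\mu$ is at most $C\lambda\sqrt t\,e^{-\sqrt t}r^{-\sigma}$. Since $\int\Theta_t\,dx=Cr^\sigma\|\mu\|$, we get $\cS(Y)\to0$. Thus typically $u^2\asymp t$ and $t\le2\tau$. Moreover $\cS(\{u\Theta_t\le\eta,\ t\le2\tau\})\le C\eta\|e\|$, which gives the lower bound for $\Theta_t$.

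For $x$ as in Step 1, consider the times $t\in[t_*,\min(t^*,2\tau)]$ with $\cE+W>L/t$. By \eqref{G2} they form a set of length at most $Cu^2/L$. By the Cauchy--Schwarz inequality, the integral of $\Theta_t(x)$ over this set is at most $Cu/\sqrt L$. Integrating against $\mu$, we conclude that typically $\cE+W=O(1/t)$. Hence $\Theta_t=O(1/\sqrt t)$ by \eqref{Theta2}.

Let $Y':=\{\sigma t-\sqrt t<u^2\le\sigma t\}$. For fixed $x$, the times in $Y'$ form a set of length $O(1+u)$. Therefore
$$\int_0^\infty F(Y'_t)\,dt\le C(\|F\|+\|\mu\|)\to0 .$$
Since typically $\Theta_t=O(1/u)$, also $\cS(Y')\to0$. This completes the proof of \eqref{s1}.

\emph{Step 3.} We have $S_t(B)\le Cr^d\cE$. The lower bound for $S_t(B_r(x))$ follows from \eqref{Theta2} and Lemma \ref{comp}(a) with $\beta_t=S_{t-1}$. Since typically $V_t\asymp t\Theta_t$, Lemma \ref{comp}(b) gives the lower bound for $\bS_t(B_r(x))$. The upper bound for $\bS_t(B)$ is \eqref{G1} at time $t-\log R$. This proves \eqref{s2}.

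For $y\in B$ and $s\le t$ we have $\Theta_{s-1}(y)\le C\Theta_{s-2}(x)$. So \eqref{gradU} and \eqref{G2} give the first claim in \eqref{s3}. The second follows from $F(B\cap Y_t)\le Ce^{-\sqrt t}r^d$ and from Lemma \ref{comp}(a) with $\beta_t=F|_{Y'_t}$.

We also have $\mu(B)\le Cr^d\Theta_t(x)$, so $e(B)=\bS_t(B)+\int_B(U_t+h)d\mu=O(r^d)$. By Besicovitch's covering theorem, $\sup_\rho\beta(B_\rho(x))/e(B_\rho(x))\to0$ in $e$-measure. This proves \eqref{max}.

\emph{Step 4.} Take compact sets $Z_k$ with $\cS(Z_k^c)\le\eta$ on which $t\to\infty$, \eqref{G1} holds and $D\ge1/C$. Let $K$ be the set of limit points of their projections to $B_2$. Then $\nu(K)\ge\|\nu\|-\eta$. For $x\in K$ and fixed $s\ge t_*$, letting $k\to\infty$ in \eqref{G1} along a subsequence gives $\nu(\overline{B_{2r_s}(x)})\ge r_s^d/C$.
\end{proof}

\section{Proof of Theorem \ref{trm2} in the flat case}\label{sec3}

In this section $d$ is an integer and $P_0=\R^d\times\{0\}$. We write points as $(z,\xi)\in\R^d\times\R^\sigma$, and we let $\pi(z,\xi)=z$ and $\cH:=\cH^d|_{P_0}$.

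\begin{prop}\label{flat}
Assume $(H_1)$ and $(H_2)$ with $\nu=\theta\cH|_{B_2}$ for a constant $\theta>0$. Then $\theta\in\Lambda_\sigma\N$.
\end{prop}

\subsection{Strategy of the proof}

The constant $c:=\pair{g_t}\cH=c_0(2\pi)^{d/2}$ does not depend on $t$, and
$$\Lambda_\sigma=\sigma/c .$$
At a typical point and scale, $\mu$ looks like a plane with mass $\alpha$ per unit area, and then $\Theta_t=c\alpha$. We shall show that $S_t\le F_t$ at this scale, up to a small relative error. As $\|\cS\|-\|\cF\|\to0$, equality must hold. This forces $U_t$ to be linear in $t$ and $c\alpha=\sigma/u$. So every sheet carries the energy $\alpha u=\Lambda_\sigma$ per unit area, and it remains to count the sheets.

The delicate step is the inequality. The stress $\bT_t$ has density of order $1$, while $S_t$ and $F_t$ have density of order $1/t$. All errors must therefore be $o(1/t)$.

\medskip

Testing \eqref{limit} with $\zeta(y)P_0^\perp y$ gives $A:P_0^\perp=0$, whence $A=P_0$. Since $\tr\bT_0(\R^n)\to d\,\|\nu\|$, no mass of $\bT_0$ remains outside $B_2$ in the limit. Together with \eqref{PD} this yields
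\begin{equation}\label{soft}
\bT_0(\R^n):P_0^\perp\to0,\qquad\bN_0(\R^n):P_0\to0 .
\end{equation}
Given $(x,t)$ and a measure $\beta$, we set
$$\beta^{x,t}(E):=r^{-d}\beta(x+rE),\qquad\alpha:=\Theta_t(x)/c,\qquad\epsilon:=c\alpha^2 .$$
Typically $\epsilon\asymp1/t$.

\begin{lemma}\label{blow}
Typically $\mu^{x,t}/\alpha\rightharpoonup\cH$ and $S_t^{x,t}/\epsilon\rightharpoonup\cH$. Moreover $\Theta_t(x+ry)/\Theta_t(x)\to e^{-|P_0^\perp y|^2/2}$ locally uniformly in $y$.
\end{lemma}

\begin{proof}
We have $\mu^{x,t}(B_1(y))^2\le CS_t^{x,t}(B_1(y))\le C(1+|y|)^{n+1}\cE$. So $\mu^{x,t}/\alpha$ has uniformly polynomial growth. Let $\bar\mu$ be any weak limit.

By the first part of \eqref{soft} and Chebyshev's inequality, typically
$$r^{-2}\int g_t(x-y)|P_0^\perp(x-y)|^2d\mu(y)=o(\Theta_t(x)).$$
Hence $\bar\mu$ is supported in $P_0$. By the second part of \eqref{soft} and Lemma \ref{comp}(a), typically $P_0\nabla(\phi_0*\bar\mu)=0$. Hence $\bar\mu$ is invariant under translations along $P_0$. As $g_0*\bar\mu(0)=c$, we get $\bar\mu=\cH$. The other claims follow.
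\end{proof}

We can now state the Pohozaev inequality. Its proof is postponed to Section \ref{secpoho}. Primes indicate quantities formed with a measure $\mu'$ in place of $\mu$.

\begin{prop}\label{poho}
Fix $R\ge1$. Typically there are $d$-planes $P\to P_0$ and convex sets $\Pi$ with
$$\mu(B_{Rr}(x)\setminus\Pi)=o(\alpha r^d)$$
and with the following property. Let $0\le\psi\in C_c^\infty(B_R)$ be fixed, let $K\subset x+r\{\psi\ge1\}$ be convex, and let $\mu':=\mu|_{K\cap\Pi}$. Then
\begin{equation}\label{pohoineq}
\sup_{s\ge t}\big(\|S_s'\|+\bN_s'(\R^n):P\big)\le r^d\big(\pair\psi{F_t^{x,t}}+o(\epsilon)\big).
\end{equation}
\end{prop}

\subsection{The profile of the solutions}

Fix an even continuous probability density $q$ with $\{q>0\}=B_1$, and let $q_t:=r^{-n}q(\cdot/r)$.

\begin{lemma}\label{equal}
We have
\begin{equation}\label{eqL1}
\int_0^\infty\|q_t*(S_t-F_t)\|_{L^1}\,dt\to0,
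\end{equation}
and typically $F_t^{x,t}/\epsilon\rightharpoonup\cH$. Furthermore, every typical statement is also typical when $\cS$ is replaced by $\cF$.
\end{lemma}

\begin{proof}
Since
\begin{equation}\label{Fmu}
F_t\le\sqrt{\sigma/t}\;\mu,
\end{equation}
the measures $F_t^{x,t}/\epsilon$ are typically locally bounded. Let $\bar F$ be a weak limit. Apply \eqref{pohoineq} with $s=t+a$ and $K=x+rK_0$, where $K_0$ is a closed ball centred on $P_0$. By Lemma \ref{blow},
\begin{equation}\label{Sa}
\frac{\|S'_{t+a}\|}{\epsilon r^d}\to\frac1c\int_{K_0}\int_{K_0}g_a(y-y')\,d\cH(y)d\cH(y').
\end{equation}
The right-hand side tends to $\cH(K_0)$ as $a\to\infty$. Hence $\bar F(K_0)\ge\cH(K_0)$ for all such balls, and so $\bar F\ge\cH$.

By Fubini's theorem,
$$\int_0^\infty\!\!\int(q_t*S_t-q_t*F_t)_+\,dp\,dt=\int\Big[\int q_t(p-x)\Big(1-\frac{q_t*F_t}{q_t*S_t}\Big)_+(p)\,dp\Big]d\cS(x,t).$$
The bracket lies in $[0,1]$. It typically tends to $0$, because $q*\bar F\ge q*\cH>0$ on $B_1$. So the left-hand side tends to $0$. Since $\|\cS\|-\|\cF\|\to0$, this proves \eqref{eqL1}. Lemma \ref{comp}(a) now gives typically $q*\bar F=q*\cH$, whence $\bar F=\cH$.

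For the last claim, take compact $Z$ with $\cS(Z^c)\le\eta$ on which \eqref{s1} holds, and let $Z':=\{(y,t):\dist(y,Z_t)<2r\}$. If $(y,t)\notin Z'$ and $|p-y|<r$, then $B_r(p)$ misses $Z_t$. So \eqref{eqL1} gives $\cF((Z')^c)\le\eta+o(1)$. On $Z'$ we have $\Theta_t(y)\ge1/(C\sqrt t)$, and hence $\cF\le C\cS$ there by \eqref{Fmu}. Thus sets of sufficiently small $\cS$-measure have small $\cF$-measure.
\end{proof}

\begin{prop}\label{linear}
We have $\|\cS-\cF\|\to0$. Typically $u(x)\Theta_t(x)\to\sigma$, so that $\epsilon\tau(x)\to\Lambda_\sigma$. Typically also, for all fixed $R,\kappa>0$,
\begin{equation}\label{height}
\mu\big(\{y\in B_{Rr}(x):|u(y)/u(x)-1|>\kappa\}\big)=o(\alpha r^d).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} We show that typically
\begin{equation}\label{ode}
U_t(x)=(1+o(1))\,t\,\Theta_t(x).
\end{equation}
Let $\zeta(y):=(1-|y-x|/r)_+$. For $s\ge t$ we have $|\zeta-q_s*\zeta|\le e^{t-s}1_{B_{2r}(x)}$. Apply \eqref{max} to the measure $\beta=\int_0^\infty|q_s*(S_s-F_s)|\,ds$, whose mass tends to $0$ by \eqref{eqL1}. Using also $F_s\le\sigma F$ and \eqref{loc1}, we obtain
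$$\Big|\int_t^\infty\pair\zeta{S_s-F_s}\,ds\Big|\le\beta(B_r(x))+Cr^d\cE=o(r^d).$$
On the other hand,
$$\int_t^\infty S_s\,ds=e-(U_t+h)\mu,\qquad\int_t^\infty F_s\,ds=e-tF_t-1_{\{\tau\le t\}}e,$$
and $1_{\{\tau\le t\}}e\le t(\sigma F-F_t)$. With \eqref{s3} we get $U_t(x)\pair\zeta\mu=t\pair\zeta{F_t}+o(r^d)$. By Lemmas \ref{blow} and \ref{equal} this means $U_t(x)\alpha=t\epsilon+o(1)$, which is \eqref{ode}.

\emph{Step 2.} For $x\in B_2$ and $0\le a\le1$ let $Y(a):=U_{a\tau(x)}(x)/u(x)$. Then $Y'(a)=u\Theta_{a\tau}/\sigma$, and
$$\int\int_0^1|aY'-Y|\,da\,de=\int\frac{|t\Theta_t-U_t|}u\,d\cF .$$
Let $Z$ be a set on which \eqref{s1} and \eqref{ode} hold. The integrand on the right tends to $0$ uniformly on $Z$. The integral over $Z^c$ is at most $\cS(Z^c)+\cF(Z^c)+C\|\mu\|$. By Lemma \ref{equal}, the whole integral therefore tends to $0$.

Since $\cS(\{t\ge\tau\})\to0$, we also have $Y(1)\to1$ in $e$-measure. Now $(Y/a)'=(aY'-Y)/a^2$. So for each $\delta>0$, in $e$-measure, $Y(a)\to a$ uniformly on $[\delta,1]$ and $Y'\to1$ in $L^1(\delta,1)$. As $Y'\ge0$ and $\int_0^\delta Y'=Y(\delta)$, it follows that $\int_0^1|Y'-1|\,da\to0$ in $e$-measure. This quantity is at most $2+C/u$, so it tends to $0$ in $L^1(e)$. Hence $\|\cS-\cF\|\to0$, and typically $u\Theta_t\to\sigma$.

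\emph{Step 3.} Choose $Z$ with $\cS(Z^c)\to0$ on which $u\Theta_t\to\sigma$ uniformly. By Lemma \ref{comp}(a), typically $S_t(B_{Rr}(x)\setminus Z_t)=o(\epsilon r^d)$. By Lemma \ref{blow}, $\Theta_t(y)\asymp\Theta_t(x)$ on this ball, and $\Theta_t(y)/\Theta_t(x)\to1$ outside a subset of $\mu$-measure $o(\alpha r^d)$. This gives \eqref{height}.
\end{proof}

\subsection{Counting the sheets}

The next lemma shows that a sheet spreads its energy evenly over the slices $\{z=\text{const}\}$. All cubes have faces parallel to the coordinate hyperplanes.

\begin{lemma}\label{sheet}
Fix $\delta\in]0,\frac12[$. Typically the following holds for every cube $Q$ of side $r$ containing $B_{\delta r}(x)$, with $\tau=\tau(x)$. First,
\begin{equation}\label{sheet1}
e\big(\{y\in Q:\tau(y)\le\tau/\delta\}\big)\le(\Lambda_\sigma+o(1))r^d .
\end{equation}
Second, there is a restriction $\mu'$ of $\mu|_Q$ such that $f_Q(z):=\int_t^\tau\int v_s'(z,\xi)^2d\xi\,ds$ satisfies
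\begin{equation}\label{sheet2}
\|f_Q-\Lambda_\sigma1_{\pi Q}\|_{L^1(\R^d)}\le(\Lambda_\sigma t/\tau+o(1))r^d .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the cubes $(Q-x)/r$ converge to a cube $Q_0$. Then $\cH(Q_0)=1$ and $\cH(\de Q_0)=0$. So \eqref{sheet1} follows from Lemma \ref{blow}, from \eqref{height}, and from $\alpha u(x)\to\Lambda_\sigma$. Take $P$ and $\Pi$ from Proposition \ref{poho} with $R=3\sqrt n$, and let $\mu':=\mu|_{Q\cap\Pi}$.

\emph{Step 1.} We claim that
\begin{equation}\label{lower}
\int f_Q\,dz\ge\big(\Lambda_\sigma(1-t/\tau)-o(1)\big)r^d .
\end{equation}
The left-hand side equals $\iint\tilde G(y-y')\,d\mu'd\mu'$, where $\tilde G:=\int_t^\tau g_s\,ds$. Let $0<\kappa<1$, let $Q^+$ be the $\kappa r$-neighbourhood of $Q$, and let $E:=Q^+\setminus(Q\cap\Pi)$. For $|w|\ge\kappa r$ we have $\tilde G(w)\le C_\kappa g_{t-1}(w)$. Therefore
$$\int f_Q\,dz\ge\cS\big((Q\cap\Pi)\times[t,\tau]\big)-\cS\big(E\times[t,\tau]\big)-C_\kappa S_{t-1}(Q).$$
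The last term is $O(r^d/t)$. By Proposition \ref{linear} and \eqref{max}, we may replace $\cS$ by $\cF$ at the cost of $o(r^d)$. By \eqref{height}, the first term is then at least $(\tau-t)\sigma\alpha r^d/u(x)-o(r^d)$, and $\tau\sigma\alpha/u(x)\to\Lambda_\sigma$. By \eqref{Fmu}, the second term is at most $\tau\sqrt{\sigma/t}\,\mu(E)\le(C\kappa+o(1))r^d$, with $C$ independent of $\kappa$. Letting $\kappa\to0$ proves \eqref{lower}.

\emph{Step 2.} In \eqref{pohoineq} let $\psi$ decrease to the indicator function of $Q_0$. By Lemma \ref{equal},
$$\sup_{s\ge t}\big(\|S'_s\|+\bN'_s(\R^n):P\big)\le(1+o(1))\epsilon r^d .$$
The limit \eqref{Sa} holds with $K_0=Q_0$. Hence
\begin{equation}\label{Nsmall}
\lim_{a\to\infty}\limsup_{k\to\infty}\frac{\bN'_{t+a}(\R^n):P}{\epsilon r^d}=0 .
\end{equation}

Write $v=v_s'$, and let $\Delta_\perp$ be the Laplacian along $P^\perp$. A direct computation gives $\de_sv=-\frac\sigma2v-\frac12r_s^2\Delta v$ and
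\begin{align*}
b(p)&:=\sigma v^2-r_s^2|P^\perp\nabla v|^2+\tfrac14r_s^2\Delta_\perp(v^2)\\
&\phantom{:}=r_s^{-2}\iint\phi_s(p-y)\phi_s(p-y')|P^\perp(y-y')|^2d\mu'(y)d\mu'(y')\ge0 .
\end{align*}
Therefore
$$\de_s(v^2)=r_s^2|P\nabla v|^2-b-r_s^2\big(\tfrac12\Delta-\tfrac14\Delta_\perp\big)v^2 .$$
Set $f_s(z):=\int v^2d\xi$ and $j_s(z):=r_s^2\int|P\nabla v|^2d\xi$. Integrating in $\xi$ we get
$$\de_sf_s\le j_s-r_s^2\,M:\nabla^2f_s,$$
where $M$ is a constant matrix with $|M|\le C$. Each unit vector $w\in\R^d$ is the projection of some $\tilde w\in P$ with $|\tilde w|\le2$, and $\de_wf_s=2\int v\,\de_{\tilde w}v\,d\xi$. Hence $r_s^2|\nabla f_s|^2\le Cf_sj_s$.

Given $\kappa\in]0,1[$, fix a smooth convex function $\Xi$ with $\Xi=0$ on $[0,1]$ and $\Xi'=1$ on $[1+\kappa,\infty[$. An integration by parts gives
$$\frac{d}{ds}\int\epsilon\,\Xi(f_s/\epsilon)\,dz\le C_\kappa\int j_s\,dz=C_\kappa N_s'(\R^n):P .$$
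For fixed $a$, the rescaled functions $f_{t+a}/\epsilon$ converge in $L^1$ to a function bounded by $1$. This follows from $\mu'^{\,x,t}/\alpha\rightharpoonup\cH|_{Q_0}$ and $\int(\phi_a*\cH)^2d\xi=c$. So by \eqref{Nsmall}, for large $a$ and then large $k$,
$$\int\big(f_s-(1+\kappa)\epsilon\big)_+dz\le\kappa\epsilon r^d\qquad\text{for all }s\ge t+a .$$

We have $\int f_s\,dz=\|S_s'\|\le2\epsilon r^d$ for all $s\ge t$. By \eqref{gauss}, if $a$ is large and $s\ge t+a$, at most a fraction $\kappa$ of this integral comes from outside the $\kappa r$-neighbourhood of $\pi Q$. Consequently $\int(f_s-\epsilon1_{\pi Q})_+dz\le C\kappa\epsilon r^d$ for $s\ge t+a$.

Now integrate over $t\le s\le\tau$. The interval $[t,t+a]$ contributes $o(r^d)$, and $\epsilon\tau\to\Lambda_\sigma$. Since $\kappa$ is arbitrary, $\int(f_Q-\Lambda_\sigma1_{\pi Q})_+dz=o(r^d)$. Together with \eqref{lower} this proves \eqref{sheet2}.
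\end{proof}

\noindent\emph{Proof of Proposition \ref{flat}.} Consider the energy on slices,
$$f(z):=\int_0^\infty\int v_s(z,\xi)^2d\xi\,ds,\qquad\int f\,dz=\|\cS\| .$$

\emph{Step 1.} We show that $f\to\theta$ in $L^1_{\loc}(\{|z|<1\})$. By \eqref{gauss}, the measures $(\int_0^\infty v_s^2ds)\,dx$ converge weakly to $\nu$ without loss of mass. Fix $\psi\in C_c^\infty(\{|\xi|<1\})$ with $0\le\psi\le1$ and $\psi=1$ near $0$. Define $f^\psi$ like $f$, but with the weight $\psi(\xi)$. Then $\|f-f^\psi\|_{L^1}\to0$, and $f^\psi\rightharpoonup\theta$ on $\{|z|<1\}$.

Let $X=\psi(\xi)(Y(z),0)$ with $Y\in C^1_c(\{|z|<1\};\R^d)$. By \eqref{TX},
$$\pair{\nabla X}{T_s}=\int v_s^2\dv X\,dx-2\int\big(\phi_s*(X\mu)-Xv_s\big)\cdot\nabla v_s\,dx .$$
The vector in parentheses lies in $P_0$ and has length at most $Cr_s\|\nabla X\|_\infty v_{s-1}$. Integrate over $s>0$, and use the Cauchy--Schwarz inequality, \eqref{loc2} and \eqref{R}. We obtain
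$$\Big|\int f^\psi\dv Y\,dz\Big|\le C\Big(\big(\bN_0(\R^n):P_0\big)^{1/2}+o(1)\Big)\|\nabla Y\|_\infty .$$
The claim follows from \eqref{soft} and Lemma \ref{allard}.

\emph{Step 2.} Fix a small $\delta>0$ and let $L:=\log(1/\delta)$. By Lemma \ref{equal}, there are sets $Z$ with $\cF(Z^c)\le\delta^2$ on which Lemma \ref{sheet} holds.

Choose $\omega\in[0,1[$ uniformly at random and put $s_l:=\delta^{-l-\omega}$ for $l\ge0$. For each $l$, tile $\R^n$ by a uniformly translated grid of cubes of side $e^{-s_l}$. The points with $\tau(x)<1/\delta$ have $e$-measure $o(1)$. For any other $x$, let $s(x)$ be the largest $s_l\le\tau(x)$. Then $\log s(x)$ is uniformly distributed in $]\log\tau(x)-L,\log\tau(x)]$. In particular, the distribution of $(x,s(x))$ under $de\,d\omega$ is at most $\cF/\delta$.

Hence for each large $k$ we can fix $\omega$ and the grids so that the following holds for all $x$ outside a set of $e$-measure at most $\eta:=C(\delta+L^{-1}\log L)$:
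\begin{itemize}
\item $(x,s(x))\in Z$ and $s(x)\le\tau(x)/L$;
\item $B_{\delta e^{-s(x)}}(x)$ lies in one cube of the grid belonging to $s(x)$.
\end{itemize}
Call a cube $Q$ of the $l$-th grid good if it contains such a point $x$ with $s(x)=s_l$. For each good cube choose one such $x$ and apply Lemma \ref{sheet}.

The time intervals $[s_l,\tau(x)]\subset[s_l,s_{l+1}[$ are disjoint for different $l$. For equal $l$ the cubes are disjoint, so $\sum_Q(v_s')^2\le v_s^2$. Hence $f\ge\sum_Qf_Q$, where the sum runs over all good cubes. By \eqref{sheet2} this implies $\sum_Q|\pi Q|\le C$. By \eqref{sheet1},
$$\int f\,dz=\|e\|+o(1)\le\Lambda_\sigma\sum_Q|\pi Q|+\eta+o(1).$$
Using \eqref{sheet2} once more, we find
$$\Big\|f-\Lambda_\sigma\sum_Q1_{\pi Q}\Big\|_{L^1}\le C\eta+o(1),$$
with $C$ independent of $\delta$. The sum is integer-valued, and $\eta\to0$ as $\delta\to0$. By Step 1 we conclude that $\theta\in\Lambda_\sigma\N$.\hfill$\square$

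\subsection{Proof of Proposition \ref{poho}}\label{secpoho}

For a symmetric matrix $A\ge0$ let
$$\ell(A):=\min\{A:P^\perp;\ P\text{ a $d$-plane}\}.$$
This function is monotone and superadditive. We first bound the tilt of the stress.

\begin{lemma}\label{tilt}
For fixed $R\ge1$ and $a\ge0$, typically $\ell\big(\bT_{t-a}(B_{Rr}(x))\big)=O(r^d/t)$.
\end{lemma}

\begin{proof}
By monotonicity and Lemma \ref{comp}(c), it suffices to bound $\ell(\bT_t(B_{r/4}(x)))$. By Lemma \ref{blow}, Lemma \ref{comp}(b) and \eqref{s2}, typically there are points $x_0,\dots,x_d\in B_{r/2}(x)$ with $W(x_i,t)=O(1/t)$ such that the vectors $(x_i-x_0)/r$, $1\le i\le d$, are uniformly linearly independent. Let $P$ be their span.

Since $x_i-x_0=(y-x_0)-(y-x_i)$ and $B_{r/2}(x)\subset B_r(x_i)$, we get $\bN_t(B_{r/2}(x)):P=O(r^d/t)$. Let $\zeta\ge0$ be a cut-off function for $B_{r/4}(x)$ in $B_{r/2}(x)$. By \eqref{loc1},
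$$\pair{\zeta P^\perp}{\bT_t}=\pair\zeta{\tr\bT_t}-\pair{\zeta P}{\bT_t}=\pair{\zeta P}{\bN_t}+O(r^d\cE)=O(r^d/t).$$
\end{proof}

This bound alone would produce errors of the same order as $S_t$. We gain an additional factor from the fact that the optimal tilt decreases under dyadic subdivision.

\begin{lemma}\label{mean}
Fix $R\ge1$ and let $B=B_{Rr}(x)$. Typically there is a $d$-plane $P$ such that
\begin{equation}\label{m1}
\int_B\int_B|P^\perp(y-y')|^2d\mu(y)d\mu(y')=O\big(r^{2d+2}t^{-2}\log t\big),
\end{equation}
and such that every Lipschitz matrix field $A=P^\perp A$ vanishing outside $B$ satisfies
\begin{equation}\label{m2}
|\pair A{\bT_t}|\le O(r^d)\big(t^{-1}\log t\,\|A\|_\infty+t^{-3/2}r\|\nabla A\|_\infty\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $R'\gg R$, and define $j=j(t)$ by $R'r\le2^{-j}<2R'r$. Averaging over translations, we find for each $k$ a grid of half-open dyadic cubes with the following property. Outside a set of $\cS$-measure $CR/R'$, the ball $B$ lies in the cube $Q=Q(x,t)$ of generation $j$ that contains $x$.

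For any cube $Q$ of generation $j\ge2$ put $t_j:=j\log2$ and $\Gamma(Q):=\ell(\bT_{t_j}(Q))$. Then $\Gamma(Q)$ is at least the sum of $\Gamma$ over the children of $Q$. If $2^J\le j<2^{J+1}$, let
$$\delta(Q):=\Gamma(Q)-\sum_{Q'}\Gamma(Q')\ge0,$$
where $Q'$ runs over the descendants of $Q$ of generation $j+J$. We claim that typically, when $B\subset Q(x,t)$,
\begin{equation}\label{drop}
\delta(Q(x,t))=O(r^dt^{-2}\log t).
\end{equation}

Call $Q$ good if
$$j\,\Gamma(Q)\le L\,e\big(Q\cap\{j/L\le u^2\le Lj\}\big).$$
By Lemma \ref{tilt}, typically $\Gamma(Q(x,t))=O(r^d/t)$. By \eqref{s1}, \eqref{s2} and Lemma \ref{comp}(b), the part of $B_r(x)$ where $u^2\asymp t$ typically has $e$-measure at least $r^d/C$. So if $L$ is large, $Q(x,t)$ is good outside a further set of small $\cS$-measure.

Fix $J$ and consider the good cubes with $2^J\le j<2^{J+1}$. The maximal ones, $Q_0$, are disjoint. Each $\delta(Q)$ is a sum of one-step decrements of $\Gamma$, and each decrement occurs for at most $J$ cubes $Q$. Telescoping gives
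$$\sum_Q\delta(Q)\le J\sum_{Q_0}\Gamma(Q_0)\le J2^{-J}L\,e\big(\{2^J/L\le u^2\le2^{J+1}L\}\big).$$
Summing over $J$, we obtain $\sum_{Q\text{ good}}(j/\log j)\,\delta(Q)\le C(L)$. Let $\beta_t$ place the mass $(j/\log j)\,\delta(Q)$ at the centre of each good cube of generation $j(t)$. Lemma \ref{comp}(a) and \eqref{s2} now give \eqref{drop}.

\emph{Step 2.} Let $Q=Q(x,t)\supset B$, and let $P$ attain the minimum defining $\Gamma(Q)$. Then
$$\delta(Q)=\sum_{Q'}\Big[\bT_{t_j}(Q'):P^\perp-\ell\big(\bT_{t_{j+J}}(Q')\big)\Big].$$
For large $k$ we have $t_j\le t$ and $t+1\le t_{j+J}$. So each bracket dominates both
$$(\bT_t-\bT_{t+1})(Q'):P^\perp\qquad\text{and}\qquad\bT_t(Q'):P^\perp-\ell(\bT_t(Q')).$$
Since $B$ is convex, the first of these bounds and \eqref{drop} give \eqref{m1}.

By \eqref{loc1} and \eqref{s2}, $\tr\bT_t(Q)=O(r^d)$. The second bound, Lemma \ref{matrix} and the Cauchy--Schwarz inequality give
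$$\sum_{Q'}|P^\perp\bT_t(Q')P|\le C\big(\tr\bT_t(Q)\,\delta(Q)\big)^{1/2}=O(r^dt^{-1}\log t).$$
Moreover $\bT_t(Q):P^\perp\le\Gamma(Q)=O(r^d/t)$. By positivity of $\bT_t$, the total variations on $Q$ of $P^\perp\bT_tP^\perp$ and $P^\perp\bT_tP$ are therefore $O(r^d/t)$ and $O(r^d/\sqrt t)$ respectively.

Split $A=AP^\perp+AP$. The first part contributes $O(r^d/t)\|A\|_\infty$. In the second part, replace $A$ on each $Q'$ by its value at the centre of $Q'$. The cubes $Q'$ have side $O(r/t)$, and \eqref{m2} follows.
\end{proof}

\noindent\emph{Proof of Proposition \ref{poho}.} Take $P$ from Lemma \ref{mean} and set $\eta:=t^{-1/4}$. Since $\mu(B)\asymp r^dt^{-1/2}$, by \eqref{m1} there is $y_0\in B$ with $\int_B|P^\perp(y-y_0)|^2d\mu=O(r^{d+2}t^{-3/2}\log t)$. The slab
$$\Pi:=\{y:|P^\perp(y-y_0)|\le\eta r\}$$
then satisfies $\mu(B\setminus\Pi)=O(r^dt^{-1}\log t)=o(\alpha r^d)$. Lemma \ref{blow} forces $P\to P_0$.

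Fix a smooth, concave, non-decreasing function $\varrho\le2$ with $\varrho(a)=a$ on $[0,1]$. The map $Y(w):=\varrho(|w|)w/|w|$ on $P^\perp$ has a symmetric differential with $0\le\nabla Y\le P^\perp$. Define
$$X(y):=\eta r\,\tilde\psi(y)\,Y\Big(\frac{P^\perp(y-y_0)}{\eta r}\Big),\qquad\tilde\psi(y):=\psi\Big(\frac{y-x}r\Big).$$
Then $\nabla X=\tilde\psi\,\nabla Y+A$, where $A=\eta r\,Y\otimes\nabla\tilde\psi$ satisfies
$$A=P^\perp A,\qquad\|A\|_\infty=O(\eta),\qquad r\|\nabla A\|_\infty=O(1).$$
By \eqref{m2}, $\pair A{\bT_t}=o(r^d/t)$. By \eqref{loc1} and \eqref{s2}, $\pair{\tr A}F=o(r^d/t)$, and the right-hand side of \eqref{loc2} is also $o(r^d/t)$.

We have $\bT_t\ge0$, $\nabla Y=P^\perp$ on $\Pi$, and $\tr\nabla Y\le\sigma$. So \eqref{loc2} and \eqref{s3} yield
$$\bT_t(K\cap\Pi):P^\perp\le\pair{\tilde\psi\,\nabla Y}{\bT_t}\le\sigma\pair{\tilde\psi}F+o(r^d/t)=\pair{\tilde\psi}{F_t}+o(r^d/t).$$
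The set $K\cap\Pi$ is convex, so it contains every segment whose endpoints lie in it. Hence $\bT'_s(\R^n)\le\bT_t(K\cap\Pi)$ for all $s\ge t$. Applying \eqref{PD} to $\mu'$ gives \eqref{pohoineq}.\hfill$\square$

\section{The general case}\label{sec4}

\noindent\emph{Proof of Theorem \ref{trm2}.}
\emph{Step 1.} The statement is local. After a translation and a dilation we may assume that $\overline{B_4}\subset\Omega$ and $\nu(\de B_2)=0$. If $\nu(B_2)=0$ there is nothing to prove in $B_2$. Otherwise $(H_1)$ holds for $\nu|_{B_2}$.

Let $\zeta\in C_c^\infty(B_4)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $B_3$. For $x\in B_3$ we have
$$u_k(x)=G*(\zeta\lambda_ku_ke^{u_k^2})(x)+\big\langle(-\Delta)^{\sigma/4}u_k,\,(-\Delta)^{\sigma/4}\big((1-\zeta)G(x-\cdot)\big)\big\rangle_{L^2}.$$
Since $\sigma<n$, the map $x\mapsto(1-\zeta)G(x-\cdot)$ is smooth from $B_3$ into $\dot H^{\sigma/2}(\R^n)$. So the last term is bounded in $C^1(\overline{B_2})$. The first term differs from $G*\mu_k$ by the potential of a positive measure of bounded mass supported outside $B_2$. Thus $(H_2)$ holds.

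\emph{Step 2.} Testing \eqref{limit} with radial vector fields shows in the usual way that $\rho^{-d}\nu(B_\rho(x))$ is non-decreasing in $\rho$. By Proposition \ref{size}, the $d$-dimensional density of $\nu$ therefore exists and is positive and finite $\nu$-almost everywhere in $B_2$. Marstrand's theorem \cite[Theorem 14.10]{Ma} states that a non-zero Radon measure can have this property only if $d$ is an integer. This proves that $\nu=0$ when $\sigma\notin\N$.

Now let $d\in\N$. A symmetric matrix with $0\le A\le I$ and $\tr A=d$ is a convex combination of orthogonal projections of rank $d$, and the combination can be chosen measurably. So by \eqref{limit}, $\nu$ is the weight of a stationary $d$-varifold. By Allard's rectifiability theorem (\cite{Al1}, \cite[\S42]{Si}), a stationary varifold whose density is positive almost everywhere is rectifiable. It remains to identify the density.

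\emph{Step 3.} At $\nu$-almost every $x_0\in B_2$, the measures $\rho^{-d}\nu(x_0+\rho\,\cdot)$ converge as $\rho\to0$ to $\theta\cH^d|_{P_0}$, for some $d$-plane $P_0$ and some $\theta>0$. Let $\tilde u_k(x):=u_k(x_0+\rho x)$ and $\tilde\lambda_k:=\rho^\sigma\lambda_k$, and form $\tilde\mu_k$ on $B_2$ accordingly. Then
$$\tilde u_k-G*\tilde\mu_k=\Big(u_k-G*\mu_k+G*\big(\mu_k|_{B_2\setminus B_{2\rho}(x_0)}\big)\Big)(x_0+\rho\,\cdot).$$
For fixed $\rho$, the last potential is non-negative and, after rescaling, tends to $0$ in $C^1_{\loc}(B_2)$, because $\|\mu_k\|\to0$. A diagonal sequence with $\rho\to0$ therefore satisfies $(H_1)$ and $(H_2)$ with limit measure $\theta\cH^d|_{P_0\cap B_2}$. Proposition \ref{flat} gives $\theta\in\Lambda_\sigma\N$.

\emph{Step 4.} Finally we verify \eqref{defect}. The right-hand side of \eqref{eq} tends to $0$ in $L^1_{\loc}(\Omega)$. Hence $(-\Delta)^{\sigma/2}u_\infty=0$ in $\Omega$, and $u_\infty$ is smooth there by the formula in Step 1. Let $w_k:=u_k-u_\infty$. The commutator $[(-\Delta)^{\sigma/2},\zeta]$ has order $\max(\sigma-1,0)<\sigma$. So by Rellich's theorem
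$$\|(-\Delta)^{\sigma/4}(\zeta w_k)\|_{L^2}^2=\int\zeta^2w_k\lambda_ku_ke^{u_k^2}dx+o(1)\to\int\zeta^2d\nu .$$
This completes the proof.\hfill$\square$

\medskip

\noindent\emph{Proof of Corollary \ref{cor}.} For $\tilde\zeta\in C_c^\infty(\Omega)$, the functions $\tilde\zeta u_k$ are bounded in $H^m(\R^n)$ and solve the equation in the interior of $\{\tilde\zeta=1\}$. So Theorem \ref{trm2} applies there with $\sigma=2m$. By \eqref{defect} and Rellich's theorem, $|\nabla^m(u_k-u_\infty)|^2dx\rightharpoonup\nu$. The claim follows from the weak convergence of $\nabla^mu_k$.\hfill$\square$

\section*{Appendix}

\begin{lemma}\label{cover}
For finite positive measures $\beta$, $\beta'$ on $\R^n$ and any $t$ we have
$$\int\frac{\pair{\omega_{x,t}}\beta}{\beta'(B_r(x))}\,d\beta'(x)\le C\|\beta\|,$$
with $C$ depending only on $n$.
\end{lemma}

\begin{proof}
Tile $\R^n$ by cubes $Q$ of diameter $r/2$. For $x\in Q$ we have $\beta'(B_r(x))\ge\beta'(Q)$. Hence for each $y$,
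$$\int\frac{\omega_{x,t}(y)}{\beta'(B_r(x))}\,d\beta'(x)\le\sum_Q\sup_{x\in Q}\omega_{x,t}(y)\le C .$$
Now integrate against $d\beta(y)$.
\end{proof}

\begin{lemma}\label{matrix}
If $A\ge0$ is symmetric and $P$ is a $d$-plane, then
$$|P^\perp AP|^2\le C\,\tr A\,\big(A:P^\perp-\ell(A)\big).$$
\end{lemma}

\begin{proof}
We may assume that $J:=P^\perp AP\ne0$. Let $O_a:=\exp(a(J-J^T)/|J|)$ and $\varphi(a):=A:O_aP^\perp O_a^T$. Then $\varphi'(0)=-2|J|$ and $|\varphi''|\le C\tr A$. Therefore
$$\ell(A)\le\inf\varphi\le\varphi(0)-\frac{|J|^2}{C\tr A}.$$
\end{proof}

The last lemma is a form of Allard's strong constancy lemma \cite{Al2}. We recall the argument, which can also be found in \cite{FWWW}.

\begin{lemma}\label{allard}
Let $B\subset\R^d$ be a ball, and let $0\le f_k\in L^1(B)$ converge in distributions to a constant $\theta$. Suppose that there are $\eta_k\to0$ with
$$\Big|\int f_k\dv Y\,dz\Big|\le\eta_k\|\nabla Y\|_\infty\qquad\text{for all }Y\in C_c^1(B;\R^d).$$
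Then $f_k\to\theta$ in $L^1_{\loc}(B)$.
\end{lemma}

\begin{proof}
By duality, $\nabla f_k=\dv A_k$ for matrix-valued measures with $\|A_k\|\le C\eta_k$. After mollifying at a sufficiently small scale and shrinking $B$, we may assume that $f_k$ and $A_k$ are smooth.

For a cut-off function $\zeta$ let $H_k:=\Delta^{-1}\dv\dv(\zeta A_k)$. Then $H_k\to0$ in distributions. By the weak $L^1$ bound for Calder\'on--Zygmund operators, $H_k\to0$ also in measure. In the interior of $\{\zeta=1\}$ the function $f_k-H_k$ is harmonic, so it converges there locally uniformly to $\theta$. Hence $f_k\to\theta$ locally in measure.

Finally, $|f_k-\theta|=(f_k-\theta)+2(\theta-f_k)_+$ and $(\theta-f_k)_+\le\theta$. So the convergence holds in $L^1_{\loc}(B)$.
\end{proof}

\end{document}
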